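\documentclass{article}
\usepackage{amsmath,amssymb,amsthm,geometry,hyperref}
\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\spec}{spec}

\begin{document}

\title{Comparison Properties of Noncommutative Sums\\ and Sharp Lieb--Thirring Constants}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that the sharp constant in the Lieb--Thirring inequality for $(-\Delta)^s$ on $\R^d$ is the semiclassical one for every $s>0$, every dimension $d$, and every Riesz exponent $\gamma\ge3$. The semiclassical bound in fact holds for general translation-invariant kinetic energies. It follows from an extension of the Golden--Thompson inequality to all functions with nonnegative fourth derivative, which we prove by cutting off both summands at a common moving level. A multiplicative version answers a question of Hein\"avaara on free multiplicative convolution, and both versions hold for finite free convolutions. We also prove, for all $p\ge2$, the sharpened triangle inequality for Schatten norms proposed by Carlen, Frank, Ivanisvili, and Lieb.
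\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Background and motivation}

Write $x_\pm=\max(\pm x,0)$. For $s>0$, the Lieb--Thirring inequality bounds the negative eigenvalues of $(-\Delta)^s+V$ on $L^2(\R^d)$:
\begin{equation}\label{eq:LT}
\Tr\big((-\Delta)^s+V\big)_-^\gamma\le L_{\gamma,d,s}\int_{\R^d}V(x)_-^{\gamma+d/(2s)}\,dx .
\end{equation}
Here $L_{\gamma,d,s}$ denotes the smallest admissible constant. Weyl asymptotics show that it is at least the semiclassical constant
\[
L^{\rm cl}_{\gamma,d,s}=\int_{\R^d}(|\xi|^{2s}-1)_-^\gamma\,\frac{d\xi}{(2\pi)^d}
=\frac{\Gamma(\gamma+1)\,\Gamma(1+\frac d{2s})}{(4\pi)^{d/2}\,\Gamma(1+\frac d2)\,\Gamma(\gamma+1+\frac d{2s})},
\]
and a basic problem is to decide when the two constants agree.

For $s=1$, they agree when $\gamma\ge3/2$. This is due to Lieb and Thirring \cite{LT} and Aizenman and Lieb \cite{AL} in dimension one, and to Laptev and Weidl \cite{LW} in all dimensions. These proofs use exact identities for one-dimensional Schr\"odinger operators and the splitting of $\Delta$ into one-dimensional pieces. Neither tool is available for fractional or polyharmonic operators. For those operators \eqref{eq:LT} is known with larger constants \cite{Dau,NW,FO,FHJN}; see \cite{Fra} for a survey. To our knowledge, it has remained open whether $L_{\gamma,d,s}=L^{\rm cl}_{\gamma,d,s}$ for any $\gamma$ when $s\ne1$.

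One semiclassical bound is insensitive to the kinetic energy. It is the bound on the partition function given by the Golden--Thompson inequality $\Tr e^{A+B}\le\Tr e^Ae^B$ \cite{Gol,Tho}. Passing from exponentials to Riesz means loses a constant factor, so it is natural to ask which other functions satisfy such an inequality.

A related comparison was found recently in free probability. Hein\"avaara \cite[Theorem 1.3]{H2} proved that
\begin{equation}\label{eq:Hein}
\int f\,d(\mu\boxplus\nu)\le\int f\,d(\mu*\nu)\qquad\text{whenever }f^{(4)}\ge0,
\end{equation}
for compactly supported probability measures $\mu,\nu$. He asked whether there is a variant for the free multiplicative convolution \cite[Section 5.9]{H2}.

We treat these problems together, with the two tools that Fujie \cite{Fuj}, following Bercovici and Voiculescu \cite{BV}, used for finite free convolutions. The first is the order on distributions, which convolutions preserve. The second is the pair of cut-up and cut-down operations. In \cite{Fuj}, cutting at a distant level removes compactness assumptions. Here we cut up one summand at $t$, cut down the other at $-t$, and let $t$ sweep the whole line. Monotonicity then bounds each increment by that of a third moment, and third moments do not detect noncommutativity.

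\subsection{Main results}

The first result identifies the sharp constant in \eqref{eq:LT} for large exponents. The meaning of the trace for general $V$ is fixed in Section~\ref{sec:LT}.

\begin{theorem}\label{thm:LT}
Let $d\ge1$ and $\gamma\ge3$. Let $\omega:\R^d\to[0,\infty)$ be measurable with sublevel sets of finite measure, and let $V:\R^d\to\R$ be measurable. Then
\[
\Tr\big(\omega(-i\nabla)+V\big)_-^\gamma\le\iint_{\R^d\times\R^d}\big(\omega(\xi)+V(x)\big)_-^\gamma\,\frac{d\xi\,dx}{(2\pi)^d}.
\]
Consequently, $L_{\gamma,d,s}=L^{\rm cl}_{\gamma,d,s}$ for every $s>0$.
\end{theorem}

Behind this lies a trace inequality. Let $\M$ be a von Neumann algebra with a faithful normal finite trace $\tau$. For self-adjoint $A,B\in\M$, the \emph{overlap measure} $\pi_{A,B}$ on $\R^2$ is determined by
\[
\int g(a)h(b)\,d\pi_{A,B}(a,b)=\tau\big(g(A)h(B)\big)
\]
for bounded Borel functions $g,h$. For matrices with orthonormal eigenbases $(u_i)$, $(v_j)$ and $\tau=\Tr$, it gives mass $|\langle u_i,v_j\rangle|^2$ to the pair of eigenvalues $(a_i,b_j)$. We write $\D f=(x^2f')'''$.

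\begin{theorem}\label{thm:trace}
Let $A,B\in\M$ be self-adjoint.
\begin{enumerate}
\item If $f$ is $C^4$ with $f^{(4)}\ge0$ on an interval containing $\spec A+\spec B$, then
\[
\tau\big(f(A+B)\big)\le\int f(a+b)\,d\pi_{A,B}.
\]
\item If $B\ge0$ and $f\in C^4(\R)$ satisfies $\D f\ge0$, then
\[
\tau\big(f(B^{1/2}AB^{1/2})\big)\le\int f(ab)\,d\pi_{A,B}.
\]
If $A$ and $B$ are positive and invertible, it suffices that $f\in C^4(0,\infty)$ and $\D f\ge0$ there.
\end{enumerate}
\end{theorem}

The choice $f=\exp$ in the first part is the Golden--Thompson inequality. Since $\D x^r=r^2(r^2-1)x^{r-2}$, the choices $f=\pm x^r$ in the second part give the Araki--Lieb--Thirring inequality \cite{LT,Ara} and its reversal for $0<r<1$. Neither inequality is used in our proofs.

The third result answers Hein\"avaara's question and extends \eqref{eq:Hein} to polynomials. Let $\mu\circledast\nu$ be the law of a product of independent random variables with laws $\mu$ and $\nu$. Let $\mu_p$ be the empirical root distribution of a polynomial $p$.

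\begin{theorem}\label{thm:conv}
\leavevmode
\begin{enumerate}
\item Let $\mu,\nu$ be compactly supported probability measures, with $\nu$ carried by $[0,\infty)$. If $f\in C^4(\R)$ and $\D f\ge0$, then
\[
\int f\,d(\mu\boxtimes\nu)\le\int f\,d(\mu\circledast\nu).
\]
For $f\in C^4(0,\infty)$, this inequality holds for all $\mu,\nu$ compactly supported in $(0,\infty)$ if and only if $\D f\ge0$.
\item Let $p,q$ be monic real-rooted polynomials of degree $n$, and let $f\in C^4(\R)$. If $f^{(4)}\ge0$, then
\[
\int f\,d\mu_{p\boxplus_nq}\le\int f\,d(\mu_p*\mu_q).
\]
If instead $\D f\ge0$ and the roots of $q$ are nonnegative, then
\[
\int f\,d\mu_{p\boxtimes_nq}\le\int f\,d(\mu_p\circledast\mu_q).
\]
\end{enumerate}
\end{theorem}

The last result concerns a problem that originates with Carbery \cite{Car}. Carlen, Frank, Ivanisvili, and Lieb \cite{CFIL} proved a sharpened triangle inequality in $L^p$. They proposed the following analogue for operators and established it for $p=2^k$.

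\begin{theorem}\label{thm:CFIL}
Let $p\ge2$, and let $A,B$ be positive operators in the Schatten class $S_p$, not both zero. Then
\[
\Tr(A+B)^p\le\left(1+\left(\frac{2\Tr(A^{p/2}B^{p/2})}{\Tr(A^p+B^p)}\right)^{2/p}\right)^{p-1}\Tr(A^p+B^p).
\]
\end{theorem}

\subsection{Organization of the paper}

Section~\ref{sec:pre} collects facts about test functions, traces, and finite free convolutions. Section~\ref{sec:comp} contains the cut-off argument and the proofs of Theorems~\ref{thm:trace} and~\ref{thm:conv}. Theorems~\ref{thm:LT} and~\ref{thm:CFIL} are proved in Section~\ref{sec:app}, except for the range $2<p<3$ of the latter, which is treated in Appendix~\ref{app}.

\section{Preliminaries}\label{sec:pre}

\subsection{Measures and test functions}

For compactly supported measures $\rho,\rho'$ on $\R$ with the same finite mass, we write $\rho\le\rho'$ if $\rho((s,\infty))\le\rho'((s,\infty))$ for all $s$. In that case $\int\chi\,d\rho\le\int\chi\,d\rho'$ for every continuous nondecreasing $\chi$.

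In the multiplicative setting, the role of $x_+^3$ is played by
\[
\phi(x)=\begin{cases}x-x^{-1}-2\log x,&x\ge1,\\0,&x\le1,\end{cases}
\qquad\qquad\phi_s(x)=s\,\phi(x/s)\quad(s>0).
\]
These functions are nondecreasing, and they satisfy $0\le\phi_s(x)\le x_+$ and $x^2\phi_s'(x)=(x-s)_+^2$.

\begin{lemma}\label{lem:taylor}
\leavevmode
\begin{enumerate}
\item If $f\in C^4[m,M]$, then $f(x)-\frac16\int_m^Mf^{(4)}(s)(x-s)_+^3\,ds$ is a polynomial of degree at most three on $[m,M]$.
\item If moreover $m>0$, then $f(x)-\frac12\int_m^M\D f(s)\,\phi_s(x)\,ds$ is a linear combination of $1$, $x$, $x^{-1}$, and $\log x$ on $[m,M]$.
\item If $f\in C^4(\R)$, then
\[
f(x)=f(0)+f'(0)x+\frac12\int_0^\infty\big[\D f(s)\,\phi_s(x)+\D f(-s)\,\phi_s(-x)\big]\,ds.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Part 1 is Taylor's formula. For parts 2 and 3, expand $g=x^2f'$ to second order with integral remainder, at $m$ and at $0$ respectively. Then divide by $x^2$ and integrate. In part 3 we use $g(0)=g'(0)=0$ and $g''(0)=2f'(0)$.
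\end{proof}

\subsection{Operators}

Let $\tau$ be a faithful normal semifinite trace on a von Neumann algebra $\M$. Elements of $\M$ are bounded, and $\one_I(A)$ denotes a spectral projection of $A$.

\begin{definition}[Cut-up and cut-down operators]
For self-adjoint $A$ and $t\in\R$, set $A|^t=\min(A,t)$ and $A|_t=\max(A,t)$.
\end{definition}

\begin{lemma}\label{lem:order}
If $X\le X'$ in $\M$, then $\tau(\one_{(s,\infty)}(X))\le\tau(\one_{(s,\infty)}(X'))$ for all $s\in\R$. In particular, $\tau(X_+^3)\le\tau((X')_+^3)$.
\end{lemma}

\begin{proof}
The ranges of $\one_{(s,\infty)}(X)$ and $\one_{(-\infty,s]}(X')$ intersect trivially. Hence the first projection is equivalent to a subprojection of $\one_{(s,\infty)}(X')$. For the last claim, integrate against $3s^2\,ds$ over $s>0$.
\end{proof}

Suppose now that $\tau(1)<\infty$. The distribution $\mu_X$ of a self-adjoint $X$ is defined by $\mu_X(I)=\tau(\one_I(X))$. The overlap measure $\pi_{A,B}$ exists: it is the joint spectral measure, at the vector $1\in L^2(\M,\tau)$, of left multiplication by $A$ and right multiplication by $B$. This construction goes back to Connes \cite{Con}. If $\tau(1)=1$ and $A,B$ are free, then $\pi_{A,B}=\mu_A\otimes\mu_B$.

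\subsection{Finite free convolutions}

For $p(z)=\prod_{i=1}^n(z-a_i)$ and $q(z)=\prod_{j=1}^n(z-b_j)$, the finite free convolutions \cite{MSS} can be written as
\begin{equation}\label{eq:perm}
p\boxplus_nq=\frac1{n!}\sum_{\sigma\in S_n}\prod_i(z-a_i-b_{\sigma(i)}),\qquad
p\boxtimes_nq=\frac1{n!}\sum_{\sigma\in S_n}\prod_i(z-a_ib_{\sigma(i)}).
\end{equation}

\begin{proposition}[\cite{MSS} and {\cite[Theorem 4.4]{AFPU}}; see {\cite[Section 2.4]{Fuj}}]\label{prop:ffc}
Let $p,\tilde p,q$ be monic real-rooted polynomials of degree $n$ with $\mu_p\le\mu_{\tilde p}$. Then $p\boxplus_nq$ is real-rooted and $\mu_{p\boxplus_nq}\le\mu_{\tilde p\boxplus_nq}$. If the roots of $q$ are nonnegative, the same holds for $\boxtimes_n$. If both $p$ and $q$ have positive roots, so does $p\boxtimes_nq$.
\end{proposition}

We handle operators and polynomials together, with the following notation.
\begin{itemize}
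\item \emph{Operator setting} ($\tau(1)<\infty$): $\rho^+=\mu_{A+B}$, $\ \rho^\times=\mu_{B^{1/2}AB^{1/2}}$, $\ \pi=\pi_{A,B}$.
\item \emph{Polynomial setting}: $\rho^+=\mu_{p\boxplus_nq}$, $\ \rho^\times=\mu_{p\boxtimes_nq}$, $\ \pi=\mu_p\otimes\mu_q$.
\end{itemize}
Whenever $\rho^\times$ appears, $B$ or the roots of $q$ are assumed nonnegative. The data are called \emph{strictly positive} if $A$ and $B$ are positive and invertible, or if all roots of $p$ and $q$ are positive.

\begin{lemma}\label{lem:exact}
In both settings, $\int f\,d\rho^+=\int f(a+b)\,d\pi$ for $f=1,x,x^2,x^3$. Also $\int f\,d\rho^\times=\int f(ab)\,d\pi$ for $f=1,x$, and, when the data are strictly positive, for $f=x^{-1},\log x$.
\end{lemma}

\begin{proof}
A word of length at most three in $A,B$ is a cyclic rotation of some $A^jB^k$. This gives the additive claim for operators. The multiplicative claim follows from traciality and, for $\log x$, from the multiplicativity of the Fuglede--Kadison determinant \cite{FK}.

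For polynomials, let $e_k$ be the $k$-th elementary symmetric function of the roots. By \eqref{eq:perm}, each $e_k$ of a convolution is the average of the values of $e_k$ for the $n!$ summands. In the additive case all summands have the same $e_1$. The first three power sums, $e_1$, $e_1^2-2e_2$, and $e_1^3-3e_1e_2+3e_3$, are therefore averaged as well. In the multiplicative case all summands have the same $e_n$, so the same reasoning applies to $e_1$, $e_{n-1}/e_n$, and $\log e_n$.
\end{proof}

\section{Comparison by moving cut-offs}\label{sec:comp}

We first isolate the cut-off argument in a form that uses only monotonicity and one exact moment. Section~\ref{sec:finite} applies it to the two settings above. Section~\ref{sec:infinite} adapts it to infinite traces, where the moments need not exist.

\subsection{A comparison principle}

\begin{lemma}\label{lem:key}
Let $\psi\in C^1(\R)$ be nondecreasing with $\psi(0)=\psi'(0)=0$, and let $w_{ij}\ge0$ for $i\le k$, $j\le l$. Suppose that compactly supported measures $\rho_{a,b}$ of a common finite mass, indexed by $a\in\R^k$ and $b\in\R^l$, satisfy the following.
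\begin{enumerate}
\item[(i)] The measure $\rho_{a,b}$ is nondecreasing in every coordinate of $a$ and of $b$.
\item[(ii)] $\int\psi\,d\rho_{a,b}=\sum_{i,j}w_{ij}\,\psi(a_i+b_j)$.
\item[(iii)] If all $a_i$ equal $t$ and all $b_j$ equal $-t$, then $\rho_{a,b}$ is concentrated at $0$.
\end{enumerate}
Then $\psi_+=\max(\psi,0)$ satisfies
\[
\int\psi_+\,d\rho_{a,b}\le\sum_{i,j}w_{ij}\,\psi_+(a_i+b_j).
\]
\end{lemma}

\begin{proof}
Put $H(a,b)=\int\psi_+\,d\rho_{a,b}$. Fix $a,b$ and define the cut-offs
\[
a_i^t=\min(a_i,t),\qquad b_j^t=\max(b_j,-t).
\]
For $t'<t$ we have $a^{t'}\le a^t$ and $b^t\le b^{t'}$. Both $\psi_+$ and $\psi-\psi_+$ are nondecreasing. Applying (i) to these two functions in turn, and then using (ii), we get
\begin{align*}
H(a^t,b^t)-H(a^{t'},b^{t'})&\le H(a^t,b^t)-H(a^{t'},b^t)\\
&\le\int\psi\,d\rho_{a^t,b^t}-\int\psi\,d\rho_{a^{t'},b^t}\\
&=\sum_{i,j}w_{ij}\int_{t'}^t\one_{\{u<a_i\}}\,\psi'(u+b_j^t)\,du.
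\end{align*}
Choose $t_0$ below and $t_1$ above all the numbers $a_i$ and $-b_j$. Then $H(a^{t_0},b^{t_0})=0$ by (iii), and $(a^{t_1},b^{t_1})=(a,b)$. Sum the last estimate over a partition of $[t_0,t_1]$ and let the mesh tend to zero. Since $u+b_j^u=(u+b_j)_+$, this gives
\[
H(a,b)\le\sum_{i,j}w_{ij}\int_{t_0}^{a_i}\psi'\big((u+b_j)_+\big)\,du.
\]
Because $\psi(0)=\psi'(0)=0$, each integral equals $\psi_+(a_i+b_j)$.
\end{proof}

\subsection{Finite traces and convolutions}\label{sec:finite}

\begin{proposition}\label{prop:extreme}
In both settings,
\begin{align}
\int(x-s)_+^3\,d\rho^+&\le\int(a+b-s)_+^3\,d\pi&&(s\in\R),\label{eq:add}\\
\int\phi_s(\pm x)\,d\rho^\times&\le\int\phi_s(\pm ab)\,d\pi&&(s>0).\label{eq:mult}
\end{align}
\end{proposition}

\begin{proof}
By shifting, dilating, or reflecting the first argument, we may take $s=0$ in \eqref{eq:add}, and $s=1$ with the plus sign in \eqref{eq:mult}. In the operator setting, we approximate $A$ and $B$ in norm by step functions of themselves. We may thus assume that both are combinations of finitely many spectral projections, $(P_i)$ and $(Q_j)$ respectively. Put $w_{ij}=\tau(P_iQ_j)\ge0$ for operators and $w_{ij}=n^{-2}$ for polynomials.

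For \eqref{eq:add}, let $\rho_{a,b}$ be the measure $\rho^+$ for $\sum a_iP_i$ and $\sum b_jQ_j$, or for the polynomials with roots $(a_i)$ and $(b_j)$. We apply Lemma~\ref{lem:key} with $\psi(x)=x^3$. Condition (i) follows from Lemma~\ref{lem:order} or Proposition~\ref{prop:ffc}, condition (ii) follows from Lemma~\ref{lem:exact}, and (iii) is clear.

For \eqref{eq:mult}, cut down the first argument at $0$. This can only raise $\rho^\times$, and it leaves the right side unchanged. By continuity we may then assume that the data are strictly positive. Let $\rho_{a,b}$ be the image of $\rho^\times$ under the logarithm, for the operators $\sum e^{a_i}P_i$ and $\sum e^{b_j}Q_j$, or for the polynomials with roots $(e^{a_i})$ and $(e^{b_j})$. Take
\[
\psi(x)=e^x-e^{-x}-2x,\qquad\text{so that}\qquad\psi_+(\log x)=\phi(x).
\]
Monotonicity in $a$ holds as before. Monotonicity in $b$ follows because $\rho^\times$ is symmetric in its two arguments; for operators, $B^{1/2}AB^{1/2}$ and $A^{1/2}BA^{1/2}$ are unitarily equivalent in $\M$. Condition (ii) is again Lemma~\ref{lem:exact}, and (iii) is clear. Lemma~\ref{lem:key} now gives \eqref{eq:mult}.
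\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:trace}]
Expand $f$ by the appropriate part of Lemma~\ref{lem:taylor}. By Lemma~\ref{lem:exact}, the terms outside the integral contribute equally to both sides. The integral is a superposition, with nonnegative weights, of functions covered by Proposition~\ref{prop:extreme}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:conv}]
Part 2 is the preceding proof in the polynomial setting. The inequalities in part 1 are Theorem~\ref{thm:trace}(2) for free $A$ and $B$, since then $\pi_{A,B}=\mu\otimes\nu$.

For the converse, suppose that $\D f<0$ on an interval $[m,M]\subset(0,\infty)$ with $m<M$. Choose two-point measures $\mu,\nu$ on $(0,\infty)$ such that all products of their atoms lie in $[m,M]$. Then $\lambda=\mu\circledast\nu-\mu\boxtimes\nu$ is carried by $[m,M]$. Lemmas~\ref{lem:taylor} and~\ref{lem:exact} give, for every $g\in C^4[m,M]$,
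\[
\int g\,d\lambda=\frac12\int_m^M\D g(s)\,k(s)\,ds,\qquad k(s)=\int\phi_s\,d\lambda .
\]
The function $k$ is continuous, and it is nonnegative by \eqref{eq:mult}. It is not identically zero, because freeness gives $\int x^2\,d\lambda=\operatorname{Var}(\mu)\operatorname{Var}(\nu)>0$. Hence $\int f\,d\lambda<0$.
\end{proof}

\begin{remark}
Theorem~\ref{thm:trace}(1) for free $A,B$ recovers \eqref{eq:Hein}, and only the identity $\pi_{A,B}=\mu_A\otimes\mu_B$ is needed. Likewise, let $U$ be a Haar unitary or orthogonal matrix of any size, and use the normalized trace. Then $\mathbb E\,\pi_{A,UBU^*}=\mu_A\otimes\mu_B$, so \eqref{eq:Hein} holds with $\mathbb E\,\mu_{A+UBU^*}$ in place of the free convolution.
\end{remark}

\subsection{Infinite traces}\label{sec:infinite}

Now let $\tau$ be semifinite. The following lemma replaces the exact third moment in the proof of Lemma~\ref{lem:key}.

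\begin{lemma}\label{lem:step}
Let $X,X'\in\M$ be self-adjoint, let $P\in\M$ be a projection, and let $\eps>0$. If $X\le X'+\eps P$, then
\[
\tau(X_+^3)\le\tau\big((X')_+^3\big)+3\eps\,\tau(PX^2P).
\]
\end{lemma}

\begin{proof}
Denote the right side by $R$, and assume $R<\infty$. Let $Y\ge0$ have a support projection of finite trace. The inequalities of H\"older and Young give
\[
3\tau(YX'Y)\le3\tau\big(Y(X')_+Y\big)\le2\tau(Y^3)+\tau\big((X')_+^3\big).
\]
Moreover $\tau(YPY)=\tau(PY^2P)$. Therefore
\begin{equation}\label{eq:var}
3\tau(YXY)-2\tau(Y^3)\le R\qquad\text{whenever }Y^2\le X^2.
\end{equation}
Fix $\delta>0$ and put $E=\one_{(\delta,\infty)}(X)$. If $e\le E$ is a projection of finite trace, then $Y=\delta e$ is admissible in \eqref{eq:var}, and $eXe\ge\delta e$. Thus $\delta^3\tau(e)\le R$, and semifiniteness gives $\tau(E)<\infty$. We may therefore take $Y=XE$ in \eqref{eq:var}, which yields $\tau(X^3E)\le R$. Finally, let $\delta\downarrow0$.
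\end{proof}

\begin{proposition}\label{prop:semi}
Let $A,B\in\M$ be self-adjoint, and let $\pi$ be a Borel measure on $\R^2$ such that
\[
\tau\big(\one_I(A)\one_J(B)\one_I(A)\big)\le\pi(I\times J)
\]
for all intervals $I,J$. Then, for every $\gamma\ge3$,
\[
\tau\big((A+B)_+^\gamma\big)\le\int(a+b)_+^\gamma\,d\pi .
\]
\end{proposition}

\begin{proof}
\emph{Step 1.} Suppose that the spectra of $A$ and $B$ lie in $\eps\mathbb Z$. Put $w_{ab}=\tau(\one_{\{a\}}(A)\one_{\{b\}}(B)\one_{\{a\}}(A))\in[0,\infty]$. For $t\in\eps\mathbb Z$, define
\[
X_t=A|^t+B|_{-t},\qquad P_t=\one_{[t,\infty)}(A).
\]
Then $X_t=0$ for very negative $t$, and $X_t=A+B$ for large $t$. Since $A|^t=A|^{t-\eps}+\eps P_t$ and $B|_{-t}\le B|_{-(t-\eps)}$, we have $X_t\le X_{t-\eps}+\eps P_t$. Furthermore, $A|^tP_t=tP_t$, and hence
\[
X_tP_t=(t+B)_+P_t,\qquad\tau(P_tX_t^2P_t)=\sum_{a\ge t}\ \sum_{b>-t}(t+b)^2\,w_{ab}.
\]
Apply Lemma~\ref{lem:step} successively for each $t$. Using $3\sum_{k=1}^mk^2\le(m+1)^3$, we obtain
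\begin{equation}\label{eq:lattice}
\tau\big((A+B)_+^3\big)\le\sum_{a+b>0}w_{ab}\cdot3\eps\sum_{-b<t\le a}(t+b)^2\le\sum_{a+b>0}(a+b+\eps)^3\,w_{ab}.
\end{equation}

\emph{Step 2.} For general $A,B$, apply \eqref{eq:lattice} to
\[
A'=\eps\lfloor A/\eps\rfloor-\eps,\qquad B'=\eps\lfloor B/\eps\rfloor .
\]
The eigenvalues $(a,b)$ of $(A',B')$ correspond to the rectangle $[a+\eps,a+2\eps)\times[b,b+\eps)$. The weight $w_{ab}$ is at most the $\pi$-measure of this rectangle, and on it the sum of the coordinates is at least $a+b+\eps$. Also $A'+B'\ge A+B-3\eps$. Lemma~\ref{lem:order} therefore gives
\[
\tau\big((A+B-3\eps)_+^3\big)\le\tau\big((A'+B')_+^3\big)\le\int(a+b)_+^3\,d\pi .
\]
Letting $\eps\downarrow0$ proves the case $\gamma=3$.

\emph{Step 3.} For $\gamma>3$ we argue as in \cite{AL}, using
\[
x_+^\gamma=c_\gamma\int_0^\infty(x-u)_+^3\,u^{\gamma-4}\,du,\qquad c_\gamma>0.
\]
We may assume $\int(a+b)_+^\gamma\,d\pi<\infty$. Apply the cubic case to $(A-u,B)$ for $u>0$. It shows in particular that the distribution of $A+B$ is $\sigma$-finite on $(0,\infty)$, as $\pi$ is on $\{a+b>0\}$. Integrating in $u$ by Tonelli's theorem completes the proof.
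\end{proof}

\begin{remark}\label{rem:sharp}
The exponent $3$ cannot be lowered in Proposition~\ref{prop:semi}. Take
\[
A=\begin{pmatrix}c+u&0\\0&c-u\end{pmatrix},\qquad B=\begin{pmatrix}0&u\\u&0\end{pmatrix}
\]
with the normalized trace. For smooth $f$, the right side of Theorem~\ref{thm:trace}(1) minus the left side equals $\frac16f^{(4)}(c)u^4+o(u^4)$. If the inequality held for $f=x_+^\gamma$ and all $c,u$, it would hold for all mollifications of $f$. Then $f''$ would be convex, which fails for $0<\gamma<3$.
\end{remark}

\section{Sharp inequalities for eigenvalues}\label{sec:app}

\subsection{Lieb--Thirring inequalities}\label{sec:LT}

Let $(\Omega,m)$ be a $\sigma$-finite measure space, let $T\ge0$ be self-adjoint on $L^2(\Omega)$, and let $V:\Omega\to\R$ be measurable. Consider the quadratic form
\[
\|T^{1/2}u\|^2+\int V|u|^2\,dm
\]
on the set of $u$ in the domain of $T^{1/2}$ with $\int|V||u|^2\,dm<\infty$. We define $\Tr(T+V)_-^\gamma$ as the supremum, over finite-dimensional subspaces of this set, of $\sum_j(E_j)_-^\gamma$, where the $E_j$ are the eigenvalues of the restricted form. By the min--max principle, this is the usual quantity whenever the form defines a semibounded self-adjoint operator.

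\begin{proposition}\label{prop:dos}
Let $N$ be a locally finite Borel measure on $[0,\infty)$. Suppose that
\begin{equation}\label{eq:dos}
\|\one_S\,\one_J(T)\|_{\rm HS}^2\le m(S)\,N(J)
\end{equation}
for all measurable $S\subset\Omega$ and all intervals $J$. Then, for $\gamma\ge3$,
\[
\Tr(T+V)_-^\gamma\le\int_\Omega\int_{[0,\infty)}\big(\lambda+V(x)\big)_-^\gamma\,dN(\lambda)\,dm(x).
\]
\end{proposition}

\begin{proof}
Put $T_k=T|^k$ and $V_k=\max(-k,\min(V,k))$. We apply Proposition~\ref{prop:semi} to the algebra of all bounded operators on $L^2(\Omega)$, with $A=-T_k$ and $B=-V_k$. By \eqref{eq:dos}, we may take $\pi$ to be the image of $N\otimes m$ under $(\lambda,x)\mapsto(-\min(\lambda,k),-V_k(x))$. Thus
\[
\Tr(T_k+V_k)_-^\gamma\le\iint\big(\min(\lambda,k)+V_k(x)\big)_-^\gamma\,dN\,dm\le\iint\big(\lambda+V(x)\big)_-^\gamma\,dN\,dm .
\]
For the second inequality, note that the first integrand vanishes if $\lambda>k$ or $V(x)>k$. In the remaining region, $\min(\lambda,k)+V_k(x)\ge\lambda+V(x)$.

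By the min--max principle, the same bound holds for the restriction of the form of $T_k+V_k$ to any finite-dimensional subspace. On such a subspace of the form domain, these restrictions converge to that of $T+V$ as $k\to\infty$. Hence so do their eigenvalues, and the claim follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:LT}]
For $T=\omega(-i\nabla)$, Plancherel's theorem gives
\[
\|\one_S\,\one_J(T)\|_{\rm HS}^2=(2\pi)^{-d}\,|S|\,|\omega^{-1}(J)|.
\]
So Proposition~\ref{prop:dos} applies, with $N$ the image of $(2\pi)^{-d}d\xi$ under $\omega$. This proves the inequality. For $\omega(\xi)=|\xi|^{2s}$, integration in $\xi$ gives $L_{\gamma,d,s}\le L^{\rm cl}_{\gamma,d,s}$.

The opposite bound is standard, and we recall the argument. Let $V$ be continuous with compact support and $V_-\ne0$. Put $H_h=h^{2s}(-\Delta)^s+V$. The unit vectors
\[
g_{y,\eta}(x)=(\pi h)^{-d/4}e^{-|x-y|^2/(2h)+i\eta\cdot x/h}
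\]
resolve the identity with respect to $(2\pi h)^{-d}\,dy\,d\eta$. By \eqref{eq:LT} and Jensen's inequality,
\[
L_{\gamma,d,s}\int V_-^{\gamma+d/(2s)}\,dx\ \ge\ h^d\Tr(H_h)_-^\gamma\ \ge\ \iint\langle g_{y,\eta},H_hg_{y,\eta}\rangle_-^\gamma\,\frac{dy\,d\eta}{(2\pi)^d}.
\]
As $h\to0$, we have $\langle g_{y,\eta},H_hg_{y,\eta}\rangle\to|\eta|^{2s}+V(y)$. Fatou's lemma now gives $L_{\gamma,d,s}\ge L^{\rm cl}_{\gamma,d,s}$.
\end{proof}

\begin{example}
Theorem~\ref{thm:LT} includes the relativistic kinetic energy $\sqrt{1-\Delta}-1$. Condition \eqref{eq:dos} also holds, with $N$ the density of states, whenever the spectral projections of $T$ have kernels that are constant on the diagonal. Examples are the Laplacians of $\mathbb Z^d$, of spheres, and of hyperbolic spaces, and the Schr\"odinger operator with a constant magnetic field.
\end{example}

\subsection{The triangle inequality in Schatten classes}

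We use the commutative theorem of \cite[Theorem 1.1]{CFIL}. For $p\ge2$ and nonnegative $f,g\in L^p$ of any measure space, not both zero, it states that
\begin{equation}\label{eq:scalar}
\int(f+g)^p\le\left(1+\left(\frac{2\int(fg)^{p/2}}{\int(f^p+g^p)}\right)^{2/p}\right)^{p-1}\int(f^p+g^p).
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm:CFIL}]
Finite-rank spectral truncations of $A$ and $B$ converge in $S_p$, and their $(p/2)$-th powers converge in $S_2$. It therefore suffices to treat matrices. For $p=2$ the claim is an identity.

Let $p\ge3$ and $\pi=\pi_{A,B}$. Proposition~\ref{prop:semi} gives $\Tr(A+B)^p\le\int(a+b)^p\,d\pi$. Now apply \eqref{eq:scalar} to the two coordinate functions on $(\R^2,\pi)$, noting that
\[
\int a^p\,d\pi=\Tr A^p,\qquad\int b^p\,d\pi=\Tr B^p,\qquad\int(ab)^{p/2}\,d\pi=\Tr(A^{p/2}B^{p/2}).
\]
The range $2<p<3$ is treated in Appendix~\ref{app}.
\end{proof}

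\section*{Final remarks}

Theorem~\ref{thm:LT} shows that the semiclassical constant is sharp for every fractional and polyharmonic operator once $\gamma\ge3$. It does not determine the smallest such $\gamma$ for a given $s$. For $s=1$, the range $\gamma\ge3/2$ of \cite{LW} is larger than ours. The matrices in Remark~\ref{rem:sharp} are, after a shift, a potential and a translation-invariant kinetic energy on $\mathbb Z/2\mathbb Z$. So Proposition~\ref{prop:dos} fails below $\gamma=3$, and any improvement must use more about the kinetic energy than \eqref{eq:dos}.

Slicing an operator along its spectral levels also underlies Rumin's approach to Lieb--Thirring inequalities \cite{Rum}, which yields non-sharp constants. In the present argument both summands are cut at once, and no constant is lost.

Theorem~\ref{thm:conv} compares the finite free convolutions with the classical ones. We do not know whether $\int f\,d\mu_{p\boxplus_nq}\le\int f\,d(\mu_p\boxplus\mu_q)$ holds for all $f$ with $f^{(4)}\ge0$.

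\appendix
\section{Proof of Theorem \ref{thm:CFIL} for $2<p<3$}\label{app}

In this range $x^p$ has a negative fourth derivative, so Theorem~\ref{thm:trace} gives the reverse comparison. We combine it with Hein\"avaara's tracial joint spectral measure \cite{H1}. For Hermitian matrices $A,B$, that theorem provides a positive measure $\mu_{A,B}$ on $\R^2$ such that
\[
\Tr\,(Hf)(xA+yB)=\int f(xa+yb)\,d\mu_{A,B}(a,b),\qquad(Hf)(x)=\int_0^1f(xt)\,\frac{1-t}{t}\,dt.
\]
This holds for all real $x,y$ and every measurable $f$ with $f(t)/t$ locally integrable.

Let $A,B\ge0$. Taking $f(t)=t_+^p$ and $\kappa=p(p+1)\mu_{A,B}$, we get
\begin{equation}\label{eq:tjsm}
\Tr(xA+yB)_+^p=\int(xa+yb)_+^p\,d\kappa .
\end{equation}
The choices $(x,y)=(-1,0)$ and $(0,-1)$ show that $\kappa$ is carried by $[0,\infty)^2$. The values and first derivatives of \eqref{eq:tjsm} at $(1,0)$ and $(0,1)$ show that the four functions
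\begin{equation}\label{eq:four}
a^p,\qquad b^p,\qquad a^{p-1}b,\qquad ab^{p-1}
\end{equation}
have the same finite integrals under $\kappa$ as under $\pi=\pi_{A,B}$. Put $r=p/2$. By \eqref{eq:scalar} on $(\R^2,\kappa)$, it remains to prove that
\begin{equation}\label{eq:goal}
\int(ab)^r\,d\kappa\le\int(ab)^r\,d\pi=\Tr(A^rB^r).
\end{equation}

For $a,b\ge0$, define
\[
K(a,b)=\int_0^1\big[(a+tb)^p-a^p-p\,t\,a^{p-1}b\big]\,t^{-r-1}\,dt .
\]
The integrand is nonnegative by convexity. We claim that
\begin{equation}\label{eq:beta}
K(a,b)+K(b,a)=\frac{\Gamma(-r)^2}{\Gamma(-p)}(ab)^r+\frac{a^p+b^p}{r}+\frac{p\,(a^{p-1}b+ab^{p-1})}{r-1}.
\end{equation}
For $a,b>0$ and $\operatorname{Re}p<0$, this is the beta integral
\[
\int_0^\infty(a+tb)^p\,t^{-r-1}\,dt=\frac{\Gamma(-r)^2}{\Gamma(-p)}(ab)^r,
\]
split at $t=1$, with the substitution $t\mapsto1/t$ on $[1,\infty)$. Both sides of \eqref{eq:beta} are meromorphic in $p$ on $\operatorname{Re}p<4$, so the identity holds for $2<p<3$. If $ab=0$, it is checked directly.

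Apply Theorem~\ref{thm:trace}(1) with $f(x)=-x^p$ to $(A+\delta,tB)$, and let $\delta\downarrow0$. Together with \eqref{eq:tjsm}, this gives
\[
\int(a+tb)^p\,d\kappa=\Tr(A+tB)^p\ge\int(a+tb)^p\,d\pi\qquad(t\ge0).
\]
By \eqref{eq:four} and Tonelli's theorem, $\int K(a,b)\,d\kappa\ge\int K(a,b)\,d\pi$. The same holds for $K(b,a)$, by exchanging $A$ and $B$. Now integrate \eqref{eq:beta} against $\kappa-\pi$. The last two terms drop out by \eqref{eq:four}, and $\Gamma(-p)<0$ for $2<p<3$. This proves \eqref{eq:goal}. \qed

\end{document}
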